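\documentclass{llncs}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb}
\usepackage{thmtools, thm-restate}

\newcommand{\IP}{\mathsf{IP}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Stable Matchings Need Superlinear Communication
in the Edge-Partition Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
When the edges of a bipartite graph are divided between two players, a
maximum matching can be found with near-linear communication. We show
that a stable matching cannot. Even if all preferences are public,
deciding whether the stable matchings of a graph with $n$ men and $n$
women are perfect takes $\Omega(n^{1+c})$ bits of randomized
communication for a constant $c>0$, and $\Omega(n^{1.03})$ bits of
deterministic communication. It follows that semi-streaming algorithms
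for stable matching need polynomially many passes.
\end{abstract}

\section{Introduction}

A stable matching instance consists of a bipartite graph $G=(A\cup B,E)$
on a set $A$ of \emph{men} and a set $B$ of \emph{women}, together with
a strict preference order for every person. An edge \emph{blocks} a
matching if each of its endpoints is unmatched or prefers the other
endpoint to its partner. A matching is \emph{stable} if no edge blocks
it. The proposal algorithm of Gale and Shapley~\cite{GS62} always finds
a stable matching, whatever the order in which men propose~\cite{MW71}.
All stable matchings cover the same people~\cite{GS85}, so either all of
them are perfect or none is.

A large graph may be spread over several machines, or may be readable
only as a stream of edges. The basic measure of difficulty in such
settings is communication in the \emph{edge-partition model}, which is
the subject of this paper. Here $|A|=|B|=n$, and every person has a
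publicly known ranking of the opposite side. The set $E$ of acceptable
pairs is divided between Alice and Bob, who may use public randomness
and any number of rounds.

Without the stability requirement, bipartite matching is well understood
in this model. Blikstad, van den Brand, Efron, Mukhopadhyay and
Nanongkai~\cite{BBEMN22} gave a deterministic protocol that finds a
maximum matching with $O(n\log^2 n)$ bits. Their bound extends to
maximum-weight matching with polynomially bounded weights and to several
related problems; see also~\cite{CJSY26} for recent work in this model.

For stable matchings, the known lower bounds divide the input in another
way. Segal~\cite{Segal07} and Gonczarowski, Nisan, Ostrovsky and
Rosenbaum~\cite{GNOR19} proved quadratic bounds when the preferences of
men and of women are held by different players, and
Rosenbaum~\cite{Ros25} proved one for stable roommates. In that model it
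is already hard to check a given matching. In the edge-partition model
the check is easy, because each player can tell which of his or her own
edges are blocking. So these arguments do not apply.

Is there a near-linear protocol for stable matching, as there is for
maximum matching? We know of no earlier bound that rules one out, and of
no protocol with strongly subquadratic communication. The corresponding
question for graph streams is whether a \emph{semi-streaming}
algorithm~\cite{FKMSZ05}, one with $n\,\mathrm{polylog}\,n$ bits of
memory, can find a stable matching in polylogarithmically many passes.
Assadi, Chen and Khanna~\cite{ACK19} proved polynomial pass lower bounds
for weighted minimum $s$-$t$ cut and for the lexicographically first
maximal independent set. We are not aware of such a bound for stable
matching.

\subsection{Our Contribution}

We answer both questions in the negative.

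\begin{restatable}{theorem}{mainthm}\label{thm:main}
There is a constant $c>0$ with the following property. For every $n$
there are public strict preferences for $n$ men and $n$ women such that,
in the edge-partition model, deciding whether the stable matchings are
perfect requires
\[
\Omega(n^{1+c})
\]
bits for randomized protocols with error at most $1/3$, and
$\Omega(n^{1.03})$ bits for deterministic protocols.
\end{restatable}

The same bounds hold for finding a stable matching, since any one of
them reveals the answer. A streaming algorithm gives a protocol in which
the players pass its memory back and forth, so we also obtain the
following.

\begin{corollary}
A randomized algorithm that finds a stable matching with probability at
least $2/3$, using $p$ passes over the edges and $\sigma$ bits of
memory, has $p\sigma=\Omega(n^{1+c})$. In particular, semi-streaming
algorithms need $n^{\Omega(1)}$ passes.
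\end{corollary}

Both answers to the problem in Theorem~\ref{thm:main} have certificates
of $O(n\log n)$ bits (Remark~\ref{rem:cert}). Hence the theorem cannot
be proved by the usual reduction from set disjointness. We instead
iterate a constant-size function whose query complexity exceeds the size
of its certificates, and lift the result to communication. Iteration of
this kind was used by Savick\'y~\cite{Sav02} and by Kothari,
Racicot-Desloges and Santha~\cite{KRS15} to separate decision trees from
subcube partitions. G\"o\"os, Pitassi and Watson~\cite{GPW18} lifted
such a separation to communication. We use the lifting theorem of
Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP21}.

The work lies in obtaining this behaviour from a stable matching
instance with few people. It is known that stable matchings can simulate
comparator networks~\cite{MS92}, but a simulation that spends a new
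person on every input bit gives no superlinear bound. We need the same
people to serve many input bits, one after another. Our two main
ingredients are a routing network that needs $13$ queries although only
$12$ of its nodes carry input (Lemma~\ref{lem:base}), and a recursive
simulation whose size is governed by the number of such nodes
(Lemma~\ref{lem:compose}).

\section{Construction of the Hard Instances}

For Boolean functions $g$ and $g'$, we write $g\circ g'$ for $g$ applied
to the values of $g'$ on disjoint blocks of variables. We let $g^0$ be
the identity on one bit and $g^k=g^{k-1}\circ g$. The function $\IP_b$
is the inner product modulo $2$ of a $b$-bit string of Alice and a
$b$-bit string of Bob.

\subsection{How a token moves}

Our networks are a finite version of rotor-routing~\cite{HLMPPW08}.

\begin{definition}
A \emph{network} is a directed multigraph without loops, with a start
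node and two sinks, called \emph{exit $0$} and \emph{exit $1$}. The arcs
leaving a node are listed in an order, called its \emph{stack}. Some
disjoint pairs of consecutive arcs are marked as \emph{cells}, at most
two in each stack. A node that has a cell is a \emph{device}. The input
has one bit for each cell, and the two arcs of the cell are swapped if
this bit is $1$.

A token begins at the start node, and always leaves its current node
along the first arc of the stack that it has not yet used. The network
\emph{computes} $g$ if, on every input $z$, the token never finds a
stack used up and arrives at exit $g(z)$.
\end{definition}

We write a stack as the list of the heads of its arcs, with cells in
brackets. For example, with start node $u$, the network
\[
u:[\text{exit }0,\,v]\qquad v:[\text{exit }0,\,\text{exit }1]
\]
computes the AND of two bits, and the network
\[
u:[a,a']\qquad v:[a,a']\qquad a: d,\,\text{exit }0\qquad
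a': d,\,\text{exit }0\qquad d: v,\,\text{exit }1
\]
computes their XOR.

The next remark lets us find the exit without tracing the token. It is
the switching-flow argument of Dohrau et al.~\cite{DGKMW17}.

\begin{remark}\label{rem:closed}
Fix an input, and let the arc set $U$ consist of an initial segment of
each stack. Suppose that at every node other than the exits, at least as
many arcs of $U$ leave as enter, where the start counts as one entering
arc. Then the token uses only arcs of $U$.
\end{remark}
\begin{proof}
When the token first leaves some node $v$ along an arc outside $U$, it
has entered $v$ more often than $U$ has arcs leaving $v$. All these
entries were along distinct arcs of $U$ or from the start, a
contradiction.
\qed
\end{proof}

\subsection{The base network}

The \emph{base network} has a start node $K$, two counters $Z_0,Z_1$,
and six \emph{hubs} $P_1,P_2,P_3,Q_1,Q_2,Q_3$. Each hub owns two
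devices. With $\{i,j,k\}=\{1,2,3\}$, the stacks are as follows.
\[
\begin{array}{l@{\qquad}l}
K & \text{the twelve devices, in any fixed order}\\[1mm]
Z_0 & K\ (\text{eight times}),\ \text{exit }0\\[1mm]
Z_1 & K\ (\text{three times}),\ \text{exit }1\\[1mm]
\text{a hub with devices } d,d' & Z_1,\ d,\ d,\ d',\ d',\ Z_0\\[1mm]
\text{each device of } P_i & [Z_0,\,P_i],\ [Q_j,\,Q_k]\\[1mm]
\text{each device of } Q_i & [P_j,\,P_k],\ [Q_i,\,Z_1]
\end{array}
\]
The node $K$ has $11$ entering arcs, each hub has six, and each device
has three. The last arc of each counter leads to an exit. So the token
never finds a stack used up, and the base network computes a function
$f\colon\{0,1\}^{24}\to\{0,1\}$. For an integer $m\ge1$, let $F_m$ be
the XOR of $m$ copies of $f$ on disjoint variables. Thus $F_1=f$.

\subsection{How men and women imitate a token}

\begin{definition}
A \emph{module} of \emph{size} $s$ is a simple bipartite graph with $s$
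women and $s+3$ men, with strict preferences, and with a \emph{start
matching} $S$ and an \emph{end matching} $T$ that both cover all women.
We require the following.
\begin{itemize}
\item Each edge of $S$ is first in its man's list and last in its
woman's list.
\item Each edge of $T$ is last in its man's list and first in its
woman's list.
\item The edges of $S\cup T$ are always present. Every other edge is
either always present, or is labelled by an input bit of Alice or Bob
and is present exactly when this bit is $1$.
\end{itemize}
The men missed by $S$ are the \emph{entry men} $e_1,e_2,e_3$. The men
missed by $T$ are the \emph{exit men} $o_0,o_1,o_2$. The \emph{degree}
of the module is its maximum degree when all edges are present.
\end{definition}

To \emph{release} an entry man is to let him propose down his list,
along present edges. A woman keeps the better of her partner and the
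proposer, and the rejected man continues down his own list. All women
stay matched, so exactly one man is proposing at any time. The process
stops when this man has no edge left, and we say that he \emph{leaves}.

\begin{definition}
A module \emph{computes} $g$ if the following holds on every input.
Starting from $S$ and releasing $e_1,e_2,e_3$ in this order makes
$o_g,o_{1-g},o_2$ leave in this order, and the final matching is $T$.
\end{definition}

\begin{remark}\label{rem:bit}
A single input bit is computed by a module of size $2$.
\end{remark}
\begin{proof}
Take women $w_0,w_1$ and the lists
\[
e_1: w_1,w_0\qquad e_2: w_1\qquad o_0: w_0\qquad o_1: w_1\qquad
w_0: e_1,o_0\qquad w_1: e_2,e_1,o_1 .
\]
The man $e_3=o_2$ has an empty list. Label the edge $e_1w_1$ by the bit,
and let $S=\{o_0w_0,o_1w_1\}$ and $T=\{e_1w_0,e_2w_1\}$. If the bit is
$0$, then $e_1$ displaces $o_0$ and $e_2$ displaces $o_1$. If it is $1$,
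then $e_1$ displaces $o_1$; later $e_2$ displaces $e_1$, who displaces
$o_0$.
\qed
\end{proof}

The next lemma runs two modules on the same women, one after the other.
This is where people are saved. To keep the graph simple we use a
theorem of Sauer and Spencer~\cite{SS78}: two graphs on $s$ vertices,
with maximum degrees $\Delta_1$ and $\Delta_2$ such that
$2\Delta_1\Delta_2<s$, can be placed on one vertex set without a common
edge.

\begin{lemma}\label{lem:series}
Let $X$ and $Y$ be modules of size at most $s$ and degree at most
$\Delta$, where $\Delta\ge1$. After padding, they can be merged into a
simple graph with $s+9\Delta^2$ women and degree at most $2\Delta$, in
which the end matching of $X$ is the start matching of $Y$. Starting
from the start matching of $X$, releasing the entry men of $X$ and then
those of $Y$ has the same effect as in the separate modules.
\end{lemma}
\begin{proof}
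Pad both modules to size $s+9\Delta^2$ with isolated edges that lie in
both the start and the end matching. In $X$, delete the exit men and
contract the end matching. In $Y$, delete the entry men and contract the
start matching. Ignoring multiplicities, we get two graphs on
$s+9\Delta^2$ vertices, each of maximum degree at most $2\Delta$. The
Sauer--Spencer theorem gives a bijection between their vertices under
which they share no edge.

Use this bijection to identify each edge of the end matching of $X$,
together with its man and woman, with an edge of the start matching of
$Y$. No other man and woman are adjacent in both modules, so the merged
graph is simple. A man's list is his list in $X$ followed by his list in
$Y$. A woman's list is her list in $Y$ followed by her list in $X$. In
both cases the two lists overlap in the identified edge.

While $X$ runs, only its exit men get past the end of their lists in
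$X$, and they have no edges in $Y$. Afterwards every matched man is at
the first edge of his list in $Y$, so $Y$ runs as it would alone.
\qed
\end{proof}

We now substitute modules into the cells of a network.

\begin{lemma}\label{lem:compose}
For every network computing a function $g$ there is a constant $C$ such
that the following holds. Suppose that each cell $i$ is given a module
computing $g_i$. For a device $v$ with one cell, let $s_v$ and
$\Delta_v$ be the size and degree of its module. For a device $v$ with
two cells, whose modules have size at most $s$ and degree at most
$\Delta\ge1$, let $s_v=s+9\Delta^2$ and $\Delta_v=2\Delta$. Then
$g(g_1,g_2,\dots)$ is computed by a module of size at most
$C+\sum_v s_v$ and degree at most $C+\max_v\Delta_v$.
\end{lemma}
\begin{proof}
We first extend the network so that three tokens use all its arcs, and
then turn it into a module.

\smallskip\noindent
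{\bf Extending the network.} After each cell in the stack of a node $v$,
insert a \emph{detour}: an arc to a new node whose only arc leads back
to $v$. Add nodes $c_0,c_1,h$, and redirect the arcs that enter exit $a$
to $c_a$, for $a=0,1$. Add three \emph{input arcs} without tails,
entering the start node, $c_0$ and $h$ respectively. There will also be
three \emph{output arcs} $\omega_0,\omega_1,\omega_2$ without heads. The
stack of $c_0$ is $\omega_0$ followed by an arc to $c_1$, and the stack
of $c_1$ is $\omega_1$.

For each node $v\ne h$, append at least one arc to $h$ to the stack of
$v$, and add arcs from $h$ to $v$, so that the in-degree and out-degree
of $v$ become equal. The stack of $h$ consists of its arcs in any order,
followed by $\omega_2$. As there are three input arcs and three output
arcs, the two degrees of $h$ are equal too. Let $d_v$ be the common
value at $v$. The extended network has no loops.

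Send one token along each input arc, in order, without resetting the
stacks. Apart from detours, the first token follows its old route, and
it leaves along $\omega_g$. The second leaves along $\omega_{1-g}$, by
the choice of the stacks of $c_0$ and $c_1$. Because degrees are
balanced, the third token cannot get stuck, so it leaves along
$\omega_2$. By then $h$ has been entered $d_h$ times. Hence the last arc
of every other stack has been used, and so every arc has been used.

\smallskip\noindent
{\bf The people.} For each device take its module, or the merger of its
two modules from Lemma~\ref{lem:series}, in the order of their cells.
For each node $v$ add women $w_{v,1},\dots,w_{v,d_v}$. We assign a man
$u_{v,i}$ to each position $i$ in the stack of $v$, and we assign a man
to each arc.
\begin{itemize}
\item If positions $i,i+1,i+2$ hold a cell and its detour, then
$u_{v,i},u_{v,i+1},u_{v,i+2}$ are the entry men of the cell's module.
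The men of the three arcs, listed as they appear for input bit $0$, are
the exit men $o_0,o_1,o_2$ of this module.
\item At any other position, $u_{v,i}$ is a new man, and he is also the
man of the arc in this position.
\item Each input arc has a new man.
\end{itemize}
Join $u_{v,i}$ to $w_{v,i}$, and put this edge first in his list and
last in hers. Number the arcs entering $v$ from $1$ to $d_v$. The man of
the $j$-th of these arcs appends $w_{v,1},\dots,w_{v,j}$ to his list, in
this order. Each of these women prefers smaller $j$.

Since the network has no loops, the graph is simple. The start matching
consists of the edges $u_{v,i}w_{v,i}$ and the start matching of the
first module of each device. The end matching joins the man of the
$j$-th arc entering $v$ to $w_{v,j}$, for all $v$ and $j$, and contains
the end matching of the last module of each device. These edges lie at
the required ends of all lists. The entry men are the men of the input
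arcs, and the exit men are the men of $\omega_0,\omega_1,\omega_2$. The
bounds on size and degree follow, because the extended network is fixed.

\smallskip\noindent
{\bf Correctness.} Say that a man \emph{arrives} at $v$ when he proposes
to $w_{v,1}$ as the man of an arc entering $v$. We claim that the $t$-th
arrival at $v$ ends by displacing $u_{v,t}$, and leaves the $t$ men who
have arrived at $w_{v,1},\dots,w_{v,t}$, in increasing order of their
numbers. Indeed, by induction the newcomer is inserted at his place in
this order, and the men after him move down by one. Their lists are long
enough, since the $i$-th smallest number is at least $i$.

Thus the men $u_{v,1},u_{v,2},\dots$ are displaced in order. If
$u_{v,t}$ is not an entry man of a cell's module, he is himself the man
of the $t$-th arc, and he proceeds to its head. Otherwise he is released
into the module of a cell $i$. The three releases of this module make
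its exit men leave in the order $o_{g_i},o_{1-g_i},o_2$, which is the
order of the arcs when the bit of the cell is $g_i$. Each of these men
then proceeds to the head of his arc.

The proposals therefore follow the three tokens on the input
$(g_1,g_2,\dots)$. So the exit men leave in the required order. Since
all arcs are used, the final matching is the end matching.
\qed
\end{proof}

\subsection{The instances}

\begin{lemma}\label{lem:instance}
Fix $m\ge1$, and let $k\ge1$ and $b=O(k)$. There is an instance of our
problem with $O((12m)^kk^2)$ men and equally many women, in which each
player builds his or her edges from an input to $F_m^k\circ\IP_b$, and
whose stable matchings are perfect if and only if this function equals
$1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:compose} to the AND network $b$ times and to the
XOR network $b-1$ times, starting from the modules of
Remark~\ref{rem:bit}. This gives a module for $\IP_b$ of size $s_0=O(b)$
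and degree $\Delta_0=O(b)$.

Suppose that $F_m^j\circ\IP_b$ has a module of size at most $s_j$ and
degree at most $\Delta_j$. Apply Lemma~\ref{lem:compose} to $m$ copies
of the base network, and then to the XOR network $m-1$ times. We get a
module for $F_m^{j+1}\circ\IP_b$ with
\[
s_{j+1}\le 12m\,(s_j+9\Delta_j^2)+O(1),\qquad
\Delta_{j+1}\le2\Delta_j+O(1).
\]
Hence $\Delta_j=O(2^jb)$. As $4<12m$, it follows that
$s_k=O((12m)^kb^2)$.

In the last module the entry men are distinct from the exit men. Delete
$e_2$ and $e_3$, and add a new woman at the end of the list of $o_1$.
Both sides now have the same size. Extend all lists arbitrarily to
public rankings. Each labelled edge, if present, goes to the player who
owns its bit, and all other edges go to Alice.

Run the Gale--Shapley algorithm, letting the men of the start matching
propose first and $e_1$ last. If the function equals $1$, then $o_1$
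reaches the new woman and the resulting stable matching is perfect.
Otherwise $o_0$ remains unmatched. By~\cite{GS85}, all stable matchings
then behave in the same way.
\qed
\end{proof}

\section{Analysis of the Instances}

For a Boolean function $g$, let $\D(g)$ be its deterministic query
complexity. Let $\R(g)$ be the least $q$ such that some randomized
algorithm, on every input, errs with probability at most $2/5$ and makes
at most $q$ queries in expectation.

\subsection{Outline of the argument}

By Lemma~\ref{lem:instance}, each level of the recursion multiplies the
number of people by $12m$. We have to show that it multiplies the query
complexity by more.

The token visits the twelve devices of the base network, and in each
device at most one cell ends up half used. The other cells have no
influence on the outcome. However, which cell is half used in one device
depends on the bits in the others, and no cell is sure to matter. An
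algorithm must therefore risk wasting its first query. This gives
$\D(f)\ge13$, which is enough for deterministic protocols.

A randomized algorithm might avoid this waste, either by accepting some
error or by cheaply sampling partial information about a subproblem. We
prevent both by taking the XOR of many copies of $f$. Its value stays
almost unpredictable until nearly all copies have been determined with
certainty.

\subsection{Active cells}

\begin{lemma}\label{lem:base}
There are inputs $z^1,z^2,z^3$ of $f$ and sets $I_1,I_2,I_3$ of twelve
cells each, with $I_1\cap I_2\cap I_3=\varnothing$, such that for every
$r\in\{1,2,3\}$ we have $f(z^r)=0$, and flipping the bit of any one cell
of $I_r$ in $z^r$ changes the value to $1$.
\end{lemma}
\begin{proof}
Fix $r$. Call the hubs $Q_r$ and $P_i$ for $i\neq r$ \emph{full}, and
call the hubs $P_r$ and $Q_i$ for $i\ne r$ \emph{empty}. The
\emph{active} cell of a device is its first cell if its hub is empty,
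and its second cell if its hub is full. Let $I_r$ be the set of active
cells. Every hub is full for some $r$ and empty for another, so no cell
lies in all three sets.

Call an arc \emph{low} if it enters $Z_0$ or a full hub, and \emph{high}
if it enters $Z_1$ or an empty hub. With $\{r,i,j\}=\{1,2,3\}$, the
stacks of the devices are the following, up to the order inside a cell.
\[
\begin{array}{l@{\qquad}l@{\qquad}l}
\text{hub} & \text{first cell} & \text{second cell}\\[1mm]
P_r\ (\text{empty}) & [Z_0,P_r]\ \text{active} & [Q_i,Q_j]\ \text{both high}\\
Q_i\ (\text{empty}) & [P_j,P_r]\ \text{active} & [Q_i,Z_1]\ \text{both high}\\
P_i\ (\text{full}) & [Z_0,P_i]\ \text{both low} & [Q_r,Q_j]\ \text{active}\\
Q_r\ (\text{full}) & [P_i,P_j]\ \text{both low} & [Q_r,Z_1]\ \text{active}
\end{array}
\]
Each active cell has one low arc and one high arc. Let $z^r$ be any
input that puts the low arc first in every active cell.

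Let $U$ consist of the low arcs of the devices, the whole stacks of $K$,
$Z_0$ and the full hubs, and the first three arcs of $Z_1$. By the
table, $U$ contains an initial segment of each stack. We compare the
arcs of $U$ that enter and leave each node.
\begin{itemize}
\item A device of an empty hub is entered once and left once. A device
of a full hub is entered three times and left three times.
\item A full hub is entered and left six times. An empty hub is neither
entered nor left.
\item The counter $Z_0$ is entered from the six devices of $P_1,P_2,P_3$
and from the three full hubs, and it is left nine times.
\item The counter $Z_1$ is entered from the three full hubs, and it is
left three times.
\item The node $K$ is entered $11$ times, and once more as the start. It
is left $12$ times.
\end{itemize}
Since $U$ has no arc into exit $1$, Remark~\ref{rem:closed} gives
$f(z^r)=0$.

Now flip one active cell, and replace its low arc in $U$ by its high
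arc. If the low arc enters a hub, remove the last arc of that hub, which
leads to $Z_0$. If the high arc enters a hub, add the first arc of that
hub, which leads to $Z_1$. Now $Z_0$ is entered eight times and $Z_1$
four times. Finally, remove the arc into exit $0$ and add the arc into
exit $1$. The new set satisfies the hypothesis of
Remark~\ref{rem:closed} for the new input, so the value is $1$.
\qed
\end{proof}

\begin{corollary}\label{cor:37}
Every decision tree that computes $f$ makes at least $37$ queries in
total on the inputs $z^1,z^2,z^3$. In particular, $\D(f)\ge13$.
\end{corollary}
\begin{proof}
On input $z^r$ the tree must query all cells of $I_r$. Its first query
lies outside $I_r$ for at least one $r$.
\qed
\end{proof}

\subsection{The communication bound}

The randomized counterpart of Corollary~\ref{cor:37} is the following
lemma, which we prove in Section~\ref{sec:random}.

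\begin{lemma}\label{lem:key}
There is an integer $m$ such that $\R(F_m^k)\ge(12.05\,m)^k/5$ for all
$k\ge0$.
\end{lemma}

We also need the main theorem of~\cite{CFKMP21}, which we state for the
inner product. This function has discrepancy at most $2^{-b/2}$.

\begin{theorem}[\cite{CFKMP21}]\label{thm:lift}
There is a constant $\gamma$ such that the following holds for every
$g\colon\{0,1\}^N\to\{0,1\}$ and $b\ge\gamma\log N$. The deterministic
communication complexity of $g\circ\IP_b$ is $\Omega(\D(g)\,b)$. Its
public-coin communication complexity with error $1/3$ is
$\Omega((q-O(1))\,b)$, where $q$ is the least depth of a randomized
decision tree for $g$ with error $1/3+2^{-b/16}$.
\end{theorem}

For $b\ge64$ the last error is below $2/5$, so $q\ge\R(g)$. We can now
derive our result.

\mainthm*

\begin{proof}
Fix $m$. The function $F_m^k$ has $(24m)^k$ variables, so
Theorem~\ref{thm:lift} applies to it with some $b\ge64$ of order $k$.
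Given a large $n$, take the largest $k$ for which the bound of
Lemma~\ref{lem:instance} is at most $n$. Then
\[
(12m)^k=\Omega(n/\log^2n).
\]
Pad the instance to $n$ men and $n$ women with isolated edges. Any
protocol for the padded instance computes $F_m^k\circ\IP_b$.

For randomized protocols, take $m$ from Lemma~\ref{lem:key}. By
Theorem~\ref{thm:lift}, the communication is
\[
\Omega\big((12.05\,m)^k\big)=\Omega\big((n/\log^2n)^{\theta}\big),
\qquad\text{where }\theta=\frac{\log(12.05\,m)}{\log(12m)}>1.
\]
So any constant $c$ with $0<c<\theta-1$ will do.

For deterministic protocols, take $m=1$. Deterministic query complexity
is multiplicative under composition~\cite{Sav02,Tal13}, so
$\D(f^k)\ge13^k$ by Corollary~\ref{cor:37}. The same calculation
applies, with $\theta=\log13/\log12>1.032$.
\qed
\end{proof}

\subsection{Randomized cost of the iterated function}\label{sec:random}

It remains to prove Lemma~\ref{lem:key}. The margin between $12.05$ and
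$12$ is small, so we cannot afford the constant-factor loss of a general
composition theorem at each level.

Let $\mu$ be the distribution on $\{0,1\}^{24}$ that, with probability
$399/400$, picks one of $z^1,z^2,z^3$ uniformly, and otherwise picks a
uniformly random string. Let $m$ be a multiple of $10$, and put
$L=12.1\,m$. For $a\in\{0,1\}$, let $\nu_a$ be the product distribution
$\mu^m$ conditioned on $F_m=a$. We identify a node of a decision tree
with the set of inputs that reach it, and we assume that no algorithm
repeats a query.

The first lemma says that $L$ queries cannot tell $\nu_0$ from $\nu_1$.
Its proof is a martingale argument of the kind used for direct product
theorems~\cite{Dru12}.

\begin{lemma}\label{lem:xor}
There is $\delta=e^{-\Omega(m)}$ such that every decision tree of depth
at most $L$ satisfies $\sum_\ell|\nu_0(\ell)-\nu_1(\ell)|\le\delta$,
where the sum is over its leaves.
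\end{lemma}
\begin{proof}
For a partial assignment $\rho$ to one copy of $f$, let $V(\rho)$ be the
least expected number of further queries that determine $f$ with
certainty, under $\mu$ conditioned on $\rho$. Then $0\le V(\rho)\le24$,
and $V(\rho)=0$ if $f$ is constant on the inputs extending $\rho$. If
$\rho'$ arises from $\rho$ by one more query, then
$V(\rho)\le1+\E V(\rho')$. By Corollary~\ref{cor:37},
\[
V(\varnothing)\ge\frac{399}{400}\cdot\frac{37}{3}>12.3.
\]

Further queries cannot decrease the sum in the lemma, so we may assume
that the tree always makes exactly $L$ queries. Run it on an input from
$\mu^m$, and let $\rho_i^t$ be what it knows about copy $i$ after $t$
queries. Given the answers so far, the copies are independent, and copy
$i$ is distributed as $\mu$ conditioned on $\rho^t_i$. Hence
\[
X_t=t+\sum_{i=1}^mV(\rho_i^t)
\]
is a submartingale. It has $X_0\ge12.3\,m$, and its increments are at
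most $25$ in absolute value. By Azuma's inequality, $X_L\ge12.2\,m$
except with probability $e^{-\Omega(m)}$. In that case
$\sum_iV(\rho_i^L)\ge m/10$, so the value of $f$ is undetermined in at
least $m/240$ copies.

Since $\mu$ has full support, there is a constant $\lambda<1$ such that
$|\E[(-1)^f\mid\rho]|\le\lambda$ whenever $\rho$ leaves $f$
undetermined. By conditional independence,
\[
\sum_\ell\big|\Pr[\ell,\,F_m=0]-\Pr[\ell,\,F_m=1]\big|
\le e^{-\Omega(m)}+\lambda^{m/240}=:\beta .
\]
In particular, the probabilities $\pi_a=\Pr[F_m=a]$ satisfy
$|\pi_0-\pi_1|\le\beta$, and so $\pi_0\ge1/3$ for large $m$. Therefore
\[
\sum_\ell|\nu_0(\ell)-\nu_1(\ell)|
\le\frac{\beta}{\pi_0}+\pi_1\Big|\frac1{\pi_0}-\frac1{\pi_1}\Big|
\le\frac{2\beta}{\pi_0}\le6\beta .
\]
\qed
\end{proof}

The second lemma turns this into a bound for composition. It uses the
online simulation behind the conflict complexity of Gavinsky, Lee,
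Santha and Sanyal~\cite{GLSS19}.

\begin{lemma}\label{lem:sim}
Let $\eta=1/L+2\delta L$. Every Boolean function $g$ satisfies
$\R(g)\le\eta\,\R(g\circ F_m)$.
\end{lemma}
\begin{proof}
Take an optimal algorithm for $g\circ F_m$. Given an input $x$ of $g$,
we simulate this algorithm on a random input whose blocks are
independent, with block $i$ drawn from $\nu_{x_i}$. On every such input
$g\circ F_m$ equals $g(x)$, so the error is at most $2/5$.

We generate the answers as they are needed. Suppose that the algorithm
queries a bit of block $i$, and that $\rho$ records the earlier answers
in this block. Let $p_a$ be the probability under $\nu_a$ that the bit
is $1$, given $\rho$. Draw a fresh uniform $\xi\in[0,1)$, and answer $1$
if $\xi<p_{x_i}$. Unless $\xi$ lies between $p_0$ and $p_1$, the answer
does not depend on $x_i$. We query $x_i$ the first time that it does.
Until then, $\rho$ has positive probability under both $\nu_0$ and
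$\nu_1$, so $p_0$ and $p_1$ are defined.

Let $Y_i$ be the number of simulated queries to block $i$. It suffices
to show that
\begin{equation}\label{eq:hazard}
\Pr[x_i\text{ is queried}]\le\eta\,\E Y_i ,
\end{equation}
since the lemma follows by summing over $i$.

Use a separate sequence of random numbers for each block. Condition on
the coins of the algorithm and on the sequences of all blocks other than
$i$. The queries to block $i$ then form a decision tree. If this tree
makes no query, both sides of~\eqref{eq:hazard} vanish. Otherwise
$Y_i\ge1$.

Consider an inner node $\rho$ of this tree, and let $\rho'$ be its child
for the answer $1$. If the simulation reaches $\rho$ without querying
$x_i$, then it would also reach $\rho$ with $x_i=0$. So the probability
that $x_i$ is queried at $\rho$ is at most
\[
\nu_0(\rho)\,|p_0-p_1|
\le|\nu_0(\rho')-\nu_1(\rho')|+|\nu_0(\rho)-\nu_1(\rho)| .
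\]
By Lemma~\ref{lem:xor}, these bounds sum to at most $2\delta$ over the
nodes at any one depth smaller than $L$. Hence
\[
\Pr[x_i\text{ is queried}]\le2\delta L+\Pr[Y_i>L]
\le\Big(2\delta L+\frac1L\Big)\E Y_i ,
\]
which proves~\eqref{eq:hazard}.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:key}]
Since $L=12.1\,m$ and $\delta=e^{-\Omega(m)}$, we have
$\eta\le1/(12.05\,m)$ when $m$ is a large enough multiple of $10$. An
algorithm for the identity on one bit that has error at most $2/5$ must
query this bit with probability at least $1/5$. So $\R(F_m^0)\ge1/5$,
and the claim follows by applying Lemma~\ref{lem:sim} $k$ times.
\qed
\end{proof}

\subsection{Limits of the construction}

The following remark shows that the hardness in Theorem~\ref{thm:main}
lies entirely in finding a stable matching, and not in checking one.

\begin{remark}\label{rem:cert}
The problem in Theorem~\ref{thm:main} and its complement both have
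nondeterministic communication complexity $O(n\log n)$.
\end{remark}
\begin{proof}
The certificate is a stable matching $M$, together with the owner of
each of its edges. Each player checks that he or she holds the edges so
assigned, and holds no edge that blocks $M$. The answer is yes exactly
when $M$ is perfect.
\qed
\end{proof}

Our exponents are small, and we do not determine the true one. The
constant $c$ is tiny because $m$ must be large. Even for $m=1$, each
player has only $24^kb=O(n^{1.28})$ input bits, so a sharper analysis of
these instances cannot give more than $\Omega(n^{1.28})$. It remains
open whether a stable matching can always be found with
$O(n^{2-\varepsilon})$ bits in the edge-partition model, for some
$\varepsilon>0$.

\begin{thebibliography}{99}

\bibitem{ACK19}
Assadi, S., Chen, Y., Khanna, S.: Polynomial pass lower bounds for graph
streaming algorithms. In: STOC (2019). arXiv:1904.04720

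\bibitem{BBEMN22}
Blikstad, J., van den Brand, J., Efron, Y., Mukhopadhyay, S., Nanongkai,
D.: Nearly optimal communication and query complexity of bipartite
matching. In: FOCS (2022). arXiv:2208.02526

\bibitem{CFKMP21}
Chattopadhyay, A., Filmus, Y., Koroth, S., Meir, O., Pitassi, T.:
Query-to-communication lifting using low-discrepancy gadgets. SIAM J.
Comput. 50 (2021). arXiv:1904.13056

\bibitem{CJSY26}
Cheng, Y., Jiang, T., Sawettamalya, P., Yu, H.: On the communication
complexity of maximum matching and negative-weight shortest paths.
arXiv:2607.05751 (2026)

\bibitem{DGKMW17}
Dohrau, J., G\"artner, B., Kohler, M., Matou\v{s}ek, J., Welzl, E.:
ARRIVAL: a zero-player graph game in NP $\cap$ coNP. In: A Journey
Through Discrete Mathematics. Springer (2017)

\bibitem{Dru12}
Drucker, A.: Improved direct product theorems for randomized query
complexity. Comput. Complex. 21 (2012)

\bibitem{FKMSZ05}
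Feigenbaum, J., Kannan, S., McGregor, A., Suri, S., Zhang, J.: On graph
problems in a semi-streaming model. Theor. Comput. Sci. 348 (2005)

\bibitem{GS62}
Gale, D., Shapley, L.S.: College admissions and the stability of
marriage. Amer. Math. Monthly 69 (1962)

\bibitem{GS85}
Gale, D., Sotomayor, M.: Some remarks on the stable matching problem.
Discrete Appl. Math. 11 (1985)

\bibitem{GLSS19}
Gavinsky, D., Lee, T., Santha, M., Sanyal, S.: A composition theorem for
randomized query complexity via max-conflict complexity. In: ICALP
(2019)

\bibitem{GNOR19}
Gonczarowski, Y.A., Nisan, N., Ostrovsky, R., Rosenbaum, W.: A stable
marriage requires communication. Games Econ. Behav. 118, 626--647 (2019)

\bibitem{GPW18}
G\"o\"os, M., Pitassi, T., Watson, T.: Deterministic communication vs.\
partition number. SIAM J. Comput. 47 (2018)

\bibitem{HLMPPW08}
Holroyd, A.E., Levine, L., M\'esz\'aros, K., Peres, Y., Propp, J.,
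Wilson, D.B.: Chip-firing and rotor-routing on directed graphs. In: In
and Out of Equilibrium 2. Birkh\"auser (2008)

\bibitem{KRS15}
Kothari, R., Racicot-Desloges, D., Santha, M.: Separating decision tree
complexity from subcube partition complexity. In: APPROX/RANDOM (2015)

\bibitem{MS92}
Mayr, E.W., Subramanian, A.: The complexity of circuit value and network
stability. J. Comput. Syst. Sci. 44 (1992)

\bibitem{MW71}
McVitie, D.G., Wilson, L.B.: The stable marriage problem. Commun. ACM 14
(1971)

\bibitem{Ros25}
Rosenbaum, W.: A quadratic lower bound for stable roommates solvability.
arXiv:2502.06464 (2025)

\bibitem{SS78}
Sauer, N., Spencer, J.: Edge disjoint placement of graphs. J. Combin.
Theory Ser. B 25 (1978)

\bibitem{Sav02}
Savick\'y, P.: On determinism versus unambiguous nondeterminism for
decision trees. ECCC TR02-009 (2002)

\bibitem{Segal07}
Segal, I.: The communication requirements of social choice rules and
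supporting budget sets. J. Econ. Theory 136 (2007)

\bibitem{Tal13}
Tal, A.: Properties and applications of Boolean function composition.
In: ITCS (2013)

\end{thebibliography}

\end{document}
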